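\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\res}{\mathbin{\llcorner}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}

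\title[Partial regularity for the SDRI and Griffith models]{Partial regularity of minimizers for the SDRI and Griffith models in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q20, 35R35, 74G65, 74R10}
\keywords{SDRI, material voids, Griffith energy, partial regularity, excess decay, singular set}

\begin{document}

\begin{abstract}
The model of Kholmatov and Piovano for stress-driven rearrangement instabilities (SDRI) is considered in dimension $n\ge2$, with an elliptic anisotropic surface tension. We prove that inside the container, and outside a closed set of dimension at most $n-1-\eta$ with $\eta>0$, the boundary of every minimizing crystal is locally a $C^{1,\alpha}$ graph or the union of two ordered $C^{1,\alpha}$ graphs that enclose a void and may collapse to a crack. The elastic strain is locally in $L^{2+\eta}$. No topological assumption is made. The proof also covers almost minimizers of the Griffith energy, whose partial regularity was open for $n\ge3$. An example shows that, unlike for the Mumford--Shah functional, flatness and small elastic energy alone do not imply regularity.
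\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of equilibrium shapes in the variational model for stress-driven rearrangement instabilities (SDRI) \cite{AT,Gr} proposed by Kholmatov and Piovano \cite{KP20}. A crystal of given volume occupies a subset $A$ of a container $\Omega\subset\R^n$ and is strained by its mismatch with a substrate. It can release elastic energy by roughening its boundary, by opening voids, or by cracking. Away from the substrate the energy is
\begin{equation}\label{eq:intro}
\int_A\C e(u):e(u)\,dx+\int_{\p^*A}\varphi(x,\nu_A)\,d\cH^{n-1}+2\int_{J_u\cap A^{(1)}}\varphi(x,\nu_u)\,d\cH^{n-1}.
\end{equation}
Cracks count twice because they are collapsed voids.

Minimizers were shown to exist without constraints on the shape in \cite{KP24} for $n=2$, and in \cite{KP26} for all $n$. The regularity obtained there consists of density estimates and of the essential closedness of the boundary and of the cracks. Finer regularity is listed as an open direction in \cite{KP26}. Smoothness results are available in the plane for graph-like films \cite{FFLM07} and for starshaped cavities \cite{FFLM11}.

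For $A=\Omega$, \eqref{eq:intro} is the Griffith energy of brittle fracture. Its minimizers satisfy density estimates \cite{CFI,CCI,FLS2} and have uniformly rectifiable cracks \cite{La}. In the plane, partial $C^{1,\alpha}$ regularity was proved by Babadjian, Iurlano and Lemenant \cite{BIL} for connected cracks and by Friedrich, Labourie and Stinson \cite{FLS1} in general. The latter authors also showed that the singular set has dimension less than one \cite{FLS3}, and connected planar cracks are fully described in \cite{LLN}. For $n\ge3$, Labourie and Lemenant \cite{LL1} proved $\eps$-regularity assuming that the crack separates the ball. Without this assumption the problem is recorded as open in \cite{LLN}. The obstacle is that the holes of a flat crack are usually closed by means of the coarea formula, which has no analogue for $e(u)$. The substitute used in \cite{FLS1}, a piecewise Korn inequality, is known only in the plane.

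We prove partial regularity for both models in every dimension (Theorems \ref{th:sdri} and \ref{th:partial}), with a singular set of dimension strictly less than $n-1$ and with higher integrability of the strain. Both results rest on an $\eps$-regularity theorem (Theorem \ref{th:eps}) which, like the planar one in \cite{FLS1}, asks that the jump of $u$ be large. For the Mumford--Shah functional one may ask instead that the bulk energy be small, and it is remarked in \cite{FLS1} that the proof given there does not yield this version. We show that this version is false for the Griffith energy (Proposition \ref{prop:hinge}).

The natural conjecture is that the singular set has dimension at most $n-2$. We do not prove this, and we do not study regularity at the substrate.

\subsection{Paper organization and detail of the proofs}

Section \ref{sec:setting} contains the setting and the statements. In Section \ref{sec:density} we collect some tools and reprove the density estimates for the gauges that we need, by the method of \cite{DCL,CCI,KP26}.

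In Section \ref{sec:compact} we classify the limits of configurations with small excess and deduce a Lipschitz approximation by at most two graphs. Only slicing and comparison are used, since inner variations involve the full gradient of $u$, which the energy does not control.

Section \ref{sec:decay} contains the decay estimate. We follow the classical scheme of Lipschitz approximation and harmonic blow-up, as in \cite[Chapter 8]{AFP}, with two new ingredients. First, \emph{the holes are never closed}. If the jump is large, then the lines of a suitable direction that miss the crack have measure $o(E)$, where $E$ is the excess. This direction can be chosen arbitrarily close to the one that calibrates the tangent plane. Hence the crack costs at least as much as a complete surface, up to $o(E)$, and we may replace it altogether by a graph. Slicing was used earlier to bound the projections of holes in \cite{LL2,La}; the point here is to combine it with a calibration at the precision $o(E)$. Second, the excess need not decay at the scales where the two faces of a thin void separate. We therefore iterate the quantity $E^2/(E+d^2)$, where $d$ measures the void, which decays at all scales thanks to Harnack's inequality. Pairs of touching graphs occur also in the scalar problem studied by Kriventsov \cite{Kr}.

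In Section \ref{sec:proofs} we prove the main results. The passage from $\eps$-regularity to porosity and to higher integrability follows ideas of David \cite{Da}, Rigot \cite{Ri}, and De Philippis and Figalli \cite{DPF}. The volume constraint is treated in Appendix \ref{app}.

\section{Mathematical setting}\label{sec:setting}

We write $y=(y',y_n)\in\R^{n-1}\times\R$ and $\cH:=\cH^{n-1}$. Balls of $\R^n$ and $\R^{n-1}$ are denoted by $B_r(x)$ and $B'_r(x')$, and $Z_r:=B'_r\times(-r,r)$. For unit vectors, $|\nu\wedge\tilde\nu|^2:=1-(\nu\cdot\tilde\nu)^2$. A \emph{rigid displacement} is an affine map $a$ with skew-symmetric gradient, and $\|a\|:=\sup_{B_1}|a|$. We refer to \cite{AFP} for sets of finite perimeter and to \cite{DM} for $GSBD^2$.

\subsection{The SDRI model}

We use the formulation of \cite{KP26}. The container $\Omega$ and the substrate $S\subset\R^n\setminus\Omega$ are bounded Lipschitz open sets, $\Omega$ is connected, and $\Sigma:=\p\Omega\cap\p S$ is a Lipschitz manifold. For $A\subset\Omega$ of finite perimeter and $U\in GSBD^2(\mathrm{Int}(\Omega\cup S\cup\Sigma))\cap H^1_\loc(S)$ let
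\begin{align*}
\cF(A,U):={}&\int_{A\cup S}\C[e(U)-M_0]:[e(U)-M_0]\,dx+\int_{\Omega\cap\p^*A}\varphi(x,\nu_A)\,d\cH\\
&+2\int_{A^{(1)}\cap J_U}\varphi(x,\nu_U)\,d\cH+\int_{\Sigma\cap\p^*A\setminus J_U}\beta\,d\cH+\int_{\Sigma\cap\p^*A\cap J_U}\varphi(x,\nu_\Sigma)\,d\cH.
\end{align*}
Here $M_0=e(u_0)\chi_\Omega$ for a fixed $u_0\in H^1(\R^n;\R^n)$, $|\beta|\le\varphi(\cdot,\nu_\Sigma)$, and $\C$ is bounded, measurable and coercive in $S$. In the container we assume:
\begin{itemize}
\item[(H1)] $\varphi$ is continuous on $\overline\Omega\times\R^n$, and each $\varphi(x,\cdot)$ is a norm with $c_1|\xi|\le\varphi(x,\xi)\le c_2|\xi|$;
\item[(H2)] $\C\in C^0(\overline\Omega)$ is symmetric and positive definite on symmetric matrices;
\item[(H3)] $D_\xi\varphi$ and $D^2_\xi\varphi$ are continuous on $\overline\Omega\times(\R^n\setminus\{0\})$, $D_\xi^2\varphi(x,\nu)$ is positive definite on $\nu^\perp$, and $|\varphi(x,\xi)-\varphi(y,\xi)|\le c_3|x-y|^\gamma|\xi|$ for some $\gamma\in(0,1)$.
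\end{itemize}
Only (H3) is new with respect to \cite{KP24,KP26}. Some condition of this kind is needed for smoothness, since the Wulff shape of a general norm can have a dense set of corners. We call $n,\varphi,\C,\gamma$ the \emph{data}. Unless stated otherwise, constants depend only on the data.

By \cite[Theorem 1.1]{KP26}, for every $\mathtt v\in(0,|\Omega|]$ the problem
\begin{equation}\label{eq:min}
\min\{\cF(A,U):\ |A|=\mathtt v\}
\end{equation}
has a solution.

\subsection{Localized energies}

A \emph{configuration} is a pair $(A,u)$, where $A\subset\Omega$ has finite perimeter and $u\in GSBD^2(\Omega)$ vanishes outside $A$. Let $\Gamma:=\Omega\cap(\p^*A\cup(J_u\cap A^{(1)}))$, with unit normal $\nu_\Gamma$. Set $\theta:=1$ on $\p^*A$ and $\theta:=2$ on the \emph{crack} $J_u\cap A^{(1)}$, and define
$$
\sigma:=\theta\,\cH\res\Gamma,\qquad \mu=\mu_{A,u}:=\C e(u):e(u)\,\mathcal L^n+\varphi(x,\nu_\Gamma)\,\sigma,\qquad K:=\Omega\cap\supp\sigma .
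$$
Near a point of $\Omega\setminus K$ the function $\chi_A$ is a.e.\ equal to $1$ or a.e.\ equal to $0$. We call the point \emph{solid} or \emph{void} accordingly, and denote by $A^\circ$ the open set of solid points.

\begin{definition}
Let $\omega:(0,\infty)\to[0,\infty]$ be nondecreasing with $\omega(0^+)=0$. A configuration $(A,u)$ is an \emph{almost minimizer with gauge $\omega$} if
$$
\mu_{A,u}(B_r(x))\le\mu_{B,v}(B_r(x))+\omega(r)r^{n-1}
$$
whenever $B_r(x)\subset\Omega$ and the configuration $(B,v)$ agrees with $(A,u)$ outside a compact subset of $B_r(x)$. We use the same name in the \emph{Griffith case}, in which $A=\Omega$ and only competitors with $B=\Omega$ are allowed.
\end{definition}

\begin{definition}
A cylinder is \emph{regular} if, in orthonormal coordinates in which it equals $Z_\rho$, one of the following holds for some $\alpha>0$:
\begin{itemize}
\item[(a)] $K$ is the graph of a $C^{1,\alpha}$ function $f^-:B'_\rho\to(-\rho,\rho)$, and $A^\circ=\{y_n<f^-(y')\}$;
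\item[(b)] $K$ is the union of the graphs of two such functions $f^-\le f^+$, and $A^\circ=\{y_n<f^-(y')\}\cup\{y_n>f^+(y')\}$.
\end{itemize}
The \emph{singular set} consists of the points of $K$ that lie in no regular cylinder. It is relatively closed in $\Omega$.
\end{definition}

In the Griffith case only (b) occurs, with $f^-=f^+$.

Let $x\in K$, $B_r(x)\subset\Omega$ and $|\nu|=1$. The \emph{excess} is
$$
E(x,r,\nu):=r^{1-n}\Big(\int_{B_r(x)}|e(u)|^2dy+\int_{B_r(x)}|\nu_\Gamma\wedge\nu|^2d\sigma\Big)+r^{\gamma/2}.
$$
We say that $B_r(x)$ is \emph{$(\delta,\nu)$-layered} if there are $-\infty\le t^-\le0\le t^+\le+\infty$, at least one of them zero, such that a point $y\in B_r(x)$ of height $s:=(y-x)\cdot\nu/r$ is
$$
\text{solid if }\ s<t^--\delta\ \text{ or }\ s>t^++\delta,\qquad\text{void if }\ t^-+\delta<s<t^+-\delta .
$$
In this case every ball $B_s(\tilde x)\subset B_r(x)$ with $\tilde x\in K$ is $(2\delta r/s,\nu)$-layered.

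If both balls $B_{r/8}(x\pm r\nu/2)$ are solid, let $a^\pm$ be the $L^2$-projections of $u$ onto the rigid displacements in these balls, let $a:=a^+-a^-$, and define the \emph{inverse jump}
$$
j(x,r,\nu):=\frac{\sqrt r+r|\nabla a|}{|a(x)|}\in(0,+\infty].
$$
Otherwise set $j(x,r,\nu):=0$. This is a variant of the normalized jump of \cite{Da,FLS1}. The triple $(x,r,\nu)$ is \emph{$\eps$-good} if $B_r(x)$ is $(\eps,\nu)$-layered, $E(x,r,\nu)\le\eps$ and $j(x,r,\nu)\le\eps$.

\subsection{Main results}

Hypotheses (H1)--(H3) are assumed throughout.

\begin{theorem}[\textbf{Regular minimizers for the SDRI model}]\label{th:sdri}
There exist $\alpha,\eta>0$ with the following property. Let $(A,U)$ be any solution of \eqref{eq:min} and let $u:=(U-u_0)\chi_A$. Then $|A\Delta A^\circ|=0$, $\Omega\cap\p A^\circ=K$ and $\cH(K\setminus\Gamma)=0$. Outside a relatively closed set of Hausdorff dimension at most $n-1-\eta$, the set $K$ is locally of the form {\rm(a)} or {\rm(b)} with $C^{1,\alpha}$ graphs. Moreover, $e(u)\in L^{2+\eta}_\loc(\Omega)$.
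\end{theorem}

\begin{theorem}[\textbf{Partial regularity of almost minimizers}]\label{th:partial}
There exists $\eta>0$ with the following property. Let $(A,u)$ be an almost minimizer, in either of the two cases, with $\omega(r)\le\Lambda r^\gamma$ for some $\Lambda$ and all small $r$. Then:
\begin{itemize}
\item[(1)] the singular set has Hausdorff dimension at most $n-1-\eta$;
\item[(2)] in regular cylinders the functions $f^\pm$ are locally of class $C^{1,\gamma/2}$;
\item[(3)] if $\mathrm{div}(\C e(u))=0$ in $A^\circ$, then $e(u)\in L^{2+\eta}_\loc(\Omega)$.
\end{itemize}
\end{theorem}

\begin{theorem}[\textbf{$\eps$-regularity}]\label{th:eps}
There exist $\eps_0,\alpha>0$ with the following property. Let $(A,u)$ be an almost minimizer with $\omega(s)\le s^\gamma$ for $s\le r$, and let $(x_0,r,\nu)$ be $\eps_0$-good. Then the cylinder with centre $x_0$, axis $\nu$ and some radius $\rho\in[r/512,r/32]$ is regular with exponent $\alpha$. Moreover,
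\begin{equation}\label{eq:morrey}
\int_{B_s(x)}|e(u)|^2dy\le\Big(\frac sr\Big)^{2\alpha}s^{n-1}\qquad\text{for all }x\in K\cap B_{r/2}(x_0),\ s\le r/2 .
\end{equation}
\end{theorem}

\begin{proposition}[\textbf{The jump condition cannot be dropped}]\label{prop:hinge}
Let $n=2$, $\varphi=|\cdot|$ and $\C=\mathrm{Id}$. For every $\eps>0$ there are a Griffith minimizer $(\omega=0)$, a singular point $x$ and $r>0$ such that $B_r(x)$ is $(\eps,e_2)$-layered, $E(x,r,e_2)\le\eps$, and every point of the horizontal diameter of $B_r(x)$ lies within $\eps r$ of $K$.
\end{proposition}

\begin{remark}
The planar configurations of \cite{KP24} satisfy in addition $\cH^1(\p A)<\infty$ and $U\in H^1_\loc(\mathrm{Int}\,A)$. By \cite[Proposition 5.1]{KP24}, the minimizers found there also minimize an auxiliary energy $\tilde\cF$, whose interior part is $\mu$. Every competitor used below is obtained by a replacement in a ball or cylinder $D$, and in $D$ it is locally $H^1$ off at most two graphs of $H^1$ functions. After deleting $\p D$ and these curves from the set, it is admissible for $\tilde\cF$. Hence Theorem \ref{th:sdri} holds for the minimizers of \cite{KP24} as well.
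\end{remark}

\section{Density estimates}\label{sec:density}

In Sections \ref{sec:density} and \ref{sec:compact} the gauge is arbitrary, and the constants do not depend on it. In the Griffith case, every competitor that we construct has no void.

For a measurable set $\cN$, let $\cN^*$ be the set of points at which $\cN$ does not have density $0$.

\begin{lemma}\label{lem:paste}
Let $(A,u)$ be an almost minimizer, let $D\subset\subset B_r(x)\subset\Omega$ be a ball or a cylinder, and let $(B,v)$ be a configuration in $D$ that agrees with $(A,u)$ near $\p D$ outside a set $\cN$. Then
$$
\mu_{A,u}(D)\le\mu_{B,v}(D)+2c_2\cH(\p D\cap\cN^*)+\omega(r)r^{n-1}.
$$
\end{lemma}

\begin{proof}
Use the competitor equal to $(B,v)$ in $D$ and to $(A,u)$ elsewhere. At points of $\p D\setminus\cN^*$ it has the same density and the same approximate jumps as $(A,u)$.
\end{proof}

Since $|\cN^*|=|\cN|$, the coarea formula shows that, for $D_\rho=B_\rho$ or $Z_\rho$ and along a subsequence,
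\begin{equation}\label{eq:wall}
|\cN_h|=o(m_h)\quad\Longrightarrow\quad\cH(\p D_\rho\cap\cN_h^*)=o(m_h)\ \text{ for a.e. }\rho .
\end{equation}

\begin{lemma}\label{lem:glue}
Let $v_h\wk v$ in $H^1(O)$, and suppose that $|\nabla v_h|^2dy$ converges weakly* to a measure that does not charge $\p D$, where $D\subset\subset O$ is open. For every $w\in v+C_c^\infty(D)$ there are $w_h\to w$ in $H^1(D)$ with $w_h=v_h$ near $\p D$.
\end{lemma}

\begin{proof}
Take $w_h:=v_h+\zeta_h(w-v_h)$, where the cutoffs $\zeta_h\in C_c^\infty(D)$ tend to $1$ slowly enough, and use Rellich's theorem.
\end{proof}

We use the following result \cite[Theorem 4.1]{CCS}. If $O$ is a bounded Lipschitz domain and $u\in GSBD^2(O)$, there is $v\in H^1(O;\R^n)$ with
\begin{equation}\label{eq:ccs}
|\{u\ne v\}|\le C_O\cH(J_u)^{\frac n{n-1}},\qquad\int_O|e(v)|^2\le C_O\int_O|e(u)|^2 .
\end{equation}
In particular, $u\in H^1_\loc(A^\circ)$ for every configuration.

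Next we recall the slicing properties of $A$ and $u$; see \cite[Section 3.11]{AFP} and \cite[Theorems 8.1 and 9.1]{DM}. The \emph{crossing number} of a segment is the sum of $\theta$ over its points in $\Gamma$. Fix $\xi\ne0$. For a.e.\ $p$ with $p,p+\xi\notin K$, the crossing number of $[p,p+\xi]$ is odd if exactly one endpoint is solid, and even otherwise. If it is zero and the endpoints are solid, then
$$
(u(p+\xi)-u(p))\cdot\xi=\int_0^1e(u)(p+s\xi)\xi\cdot\xi\,ds .
$$
Let $P$ be a measurable set of points $p$ such that $[p,p+\xi]\subset D$ has solid endpoints and crossing number less than $2$. For a rigid displacement $b$, the function $b\cdot\xi$ is constant in the direction $\xi$. Hence, for all rigid $a$ and $b$,
\begin{equation}\label{eq:slice}
\int_P|(b-a)\cdot\xi|^2\le3|\xi|^2\Big(\int_P|u-a|^2+\int_{P+\xi}|u-b|^2\Big)+3|\xi|^4\int_D|e(u)|^2 .
\end{equation}
By the area formula, if $\xi_n\ne0$ and $g\ge0$, then
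\begin{equation}\label{eq:area}
\int g\,|\nu_\Gamma\cdot\xi|\,d\sigma=|\xi_n|\int_{\R^{n-1}}\ \sum_{y\in\Gamma\cap((p',0)+\R\xi)}g(y)\theta(y)\,dp'.
\end{equation}

To \emph{rescale} a ball $B_r(x)$ means to pass to $O^T(A-x)/r$ and $r^{-1/2}O^Tu(x+rO\,\cdot)$ in $B_1$, with $O$ orthogonal, and to transform $\varphi$ and $\C$ accordingly. The quantity $j$ and the integral part of $E$ are invariant. The last term of $E$ and the gauge always refer to the original radius. A \emph{blow-up sequence} $(A_h,u_h)$ consists of rescalings of almost minimizers, with gauges $\omega_h$, in balls of radii $r_h$ such that $r_h+\omega_h(r_h)\to0$. We pass to subsequences without mention. Thus the rescaled coefficients $\varphi_h$ and $\C_h$ converge to limits $\varphi_0$ and $\C_0$ that do not depend on $y$.

\begin{proposition}\label{prop:density}
There are $c_*,C_*,\eps_*>0$ such that, if $B_r(x)\subset\Omega$ and $r+\omega(r)\le\eps_*$, every almost minimizer satisfies
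$$
\mu(B_r(x))\le C_*r^{n-1},\qquad\text{and}\qquad\sigma(B_r(x))\ge c_*r^{n-1}\ \text{ if }x\in K .
$$
In particular, $\sigma$ is comparable to $\cH\res K$ and $\cH(K\setminus\Gamma)=0$.
\end{proposition}

\begin{proof}
The upper bound follows from Lemma \ref{lem:paste} with $D=B_\rho(x)$, $(B,v)=(D,0)$ and $\rho\nearrow r$. Let $m(r):=r^{1-n}\mu(B_r(x))$. We claim that there is $C_0$ such that for every $\tau\in(0,1/8)$ there is $\eps(\tau)>0$ with
\begin{equation}\label{eq:dcl}
r+\omega(r)+r^{1-n}\sigma(B_r(x))\le\eps(\tau),\quad\omega(r)\le\eps(\tau)m(r)\quad\Longrightarrow\quad m(\tau r)\le C_0\tau m(r).
\end{equation}
Consider a blow-up sequence with $s_h:=\sigma_h(B_1)\to0$ and $\omega_h(r_h)=o(m_h)$, where $m_h:=\mu_h(B_1)\ge c_1s_h$ is positive. Then $s_h^{n/(n-1)}=o(m_h)$. By the relative isoperimetric inequality, either $|A_h\cap B_1|$ or $|B_1\setminus A_h|$ is $o(m_h)$. In the first case the empty competitor and \eqref{eq:wall} give $\mu_h(B_{1/2})=o(m_h)$.

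In the second case let $v_h$ be given by \eqref{eq:ccs}. Then $(B_1,v_h)$ agrees with $(A_h,u_h)$ outside a set of measure $o(m_h)$. By Korn's inequality, $(v_h-a_h)/\sqrt{m_h}\wk v$ in $H^1(B_1)$ for suitable rigid $a_h$, with $\|v\|_{H^1}\le C$. Lower semicontinuity, Lemmas \ref{lem:paste} and \ref{lem:glue}, and \eqref{eq:wall} give
$$
\int_{B_\rho}\C_0e(v):e(v)\le\limsup_{h\to\infty}\frac{\mu_h(B_\rho)}{m_h}\le\int_{B_\rho}\C_0e(w):e(w)
$$
for a.e.\ $\rho$ and all $w\in v+C_c^\infty(B_\rho)$. So $v$ solves a constant-coefficient elliptic system, and $|\nabla v|\le C$ in $B_{1/2}$. Taking $w=v$ and $\rho\in(\tau,2\tau)$ we get $\mu_h(B_\tau)\le C\tau^nm_h$ for large $h$. This proves \eqref{eq:dcl}.

Fix $\tau_1$ with $C_0\tau_1\le1/2$ and set $\bar\eps:=c_1\eps(\tau_1)/2$. If $\eps_*$ is small and $m(r)\le\bar\eps$, then
$$
m(\tau_1r)\le\max\{m(r)/2,\ \tau_1^{1-n}\omega(r)/\eps(\tau_1)\}\le\bar\eps ,
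$$
and by iteration $m(\tau_1^kr)\to0$. This is impossible at $\sigma$-a.e.\ $x$. By approximation, $m(r)\ge\bar\eps$ for all $x\in K$ and all admissible $r$. Finally, fix $\tau_2$ with $C_0C_*\tau_2<\bar\eps$. For $\eps_*$ small, \eqref{eq:dcl} with $\tau=\tau_2$ shows that $\sigma(B_r(x))\ge\frac12\eps(\tau_2)r^{n-1}$. The last assertion follows from \cite[Theorem 2.56]{AFP}.
\end{proof}

\section{Compactness and Lipschitz approximation}\label{sec:compact}

Along a blow-up sequence we may assume that $\mu_h\wk^*\mu_0$ and $\sigma_h\wk^*\sigma_0$ in $B_1$. By Proposition \ref{prop:density}, $K_h$ converges in the sense of Kuratowski to $K_0:=B_1\cap\supp\sigma_0$, and both $\sigma_0$ and $\mu_0\res K_0$ are comparable to $\cH\res K_0$. We may also assume that each component $U$ of $B_1\setminus K_0$ is \emph{solid} or \emph{void}, meaning that every compact subset of $U$ is so for large $h$.

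We call the sequence \emph{relaxed} if $\mu_0(B_1\setminus K_0)=0$. By Korn's inequality, each solid component $U$ then has rigid displacements $a_h^U$ with $u_h-a_h^U\to0$ in $H^1_\loc(U)$. We may assume that all the sequences $\|a_h^U-a_h^V\|$ have limits in $[0,\infty]$. Two components are \emph{equivalent} if both are void, or if both are solid and this limit is zero.

Let $\phi$ be $\varphi_0$ or $\varphi_h(0,\cdot)$, and let $z:=D\phi(e_n)$. Then $z_n=\phi(e_n)\ge c_1$ and $|z|\le c_2$. By (H3), $\phi(\nu)-z\cdot\nu$ is comparable to $|\nu-e_n|^2$ on the unit sphere. Applying this to $\pm\nu$ we get
\begin{equation}\label{eq:calib}
c|\nu'|^2\le\phi(\nu)-|z\cdot\nu|\le C|\nu'|^2\qquad\text{for }|\nu|=1 .
\end{equation}

\begin{lemma}\label{lem:compare}
Consider a relaxed sequence, a ball or cylinder $D\subset\subset B_1$, a plane $\Pi=\{y_n=t\}$, and a compact set $W\subset\p D$ containing $\p D\cap(K_0\cup\Pi)$. Suppose that the points of $\p D\setminus W$ above $\Pi$ lie in components equivalent to $U^+$, and those below $\Pi$ in components equivalent to $U^-$. Then
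$$
\mu_0(D)\le q\,\varphi_0(e_n)\cH(D\cap\Pi)+2c_2\cH(W),
$$
where $q=0$ if $U^+$ and $U^-$ are equivalent, and otherwise $q$ is the number of solid components among them. In particular, if all the components meeting an open set $O\subset B_1$ are equivalent, then $K_0\cap O=\emptyset$.
\end{lemma}

\begin{proof}
Let $(B_h,v_h)$ be the configuration that on each side of $\Pi$ is void, or solid with displacement $a_h^{U^\pm}$, according to the type of $U^\pm$. If $U^\pm$ are solid and equivalent, we use the same displacement on both sides. Given a compact set $W'\subset\p D\setminus W$, take a cutoff $\zeta$ equal to $1$ near $W'$ and supported in a small neighbourhood of $W'$. On $\supp\zeta$ we have $A_h=B_h$ for large $h$, and $u_h-v_h\to0$ in $H^1$. Apply Lemma \ref{lem:paste} to $(B_h,v_h+\zeta(u_h-v_h))$, let $h\to\infty$, and then let $W'$ exhaust $\p D\setminus W$. For the last assertion, use balls $D\subset\subset O$ with $\cH(K_0\cap\p D)=0$.
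\end{proof}

\begin{lemma}\label{lem:flat}
Consider a relaxed sequence and a ball $B\subset B_1$ centred on $\Pi=\{y_n=t\}$ with $K_0\cap B=\Pi\cap B$. Then the two halves of $B$ lie in nonequivalent components. If $q\in\{1,2\}$ of them are solid, then $\mu_0=q\varphi_0(e_n)\cH\res\Pi$ in $B$, and
$$
\int_D|e(u_h)|^2+\int_D|\nu_\Gamma'|^2d\sigma_h\to0\qquad\text{for all }D\subset\subset B .
$$
\end{lemma}

\begin{proof}
Let $D\subset\subset B$ be a ball centred on $\Pi$. By Lemma \ref{lem:compare}, the halves are not equivalent and $\mu_0(D)\le q\varphi_0(e_n)\cH(D\cap\Pi)$. We claim that
\begin{equation}\label{eq:lsc}
\liminf_{h\to\infty}\int_D|\nu_\Gamma\cdot\xi|\,d\sigma_h\ge q\,\cH(D\cap\Pi)\qquad\text{whenever }\xi_n=1 .
\end{equation}
Since $\mu_0(\p D)=0$, the lemma follows from \eqref{eq:lsc} with $\xi=z/z_n$ and from \eqref{eq:calib}.

Fix a disc $D'\subset\subset D\cap\Pi$ and a small $\varsigma>0$. Let $Y_h$ be the set of $p\in D'$ for which $p+[-\varsigma,\varsigma]\xi$ has crossing number less than $q$. For large $h$ this set does not depend on $\varsigma$. By \eqref{eq:area} it suffices to show that $\cH(Y_h)\to0$. If $q=1$, then $Y_h$ is negligible.

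If $q=2$, let $a_h$ be the difference of the rigid displacements of the two halves. Then $\liminf\|a_h\|>0$, and we may assume that $a_h/\|a_h\|\to a$. A nonzero rigid displacement cannot vanish on a hyperplane, so $a\cdot\xi\not\equiv0$ on $\Pi$ for a dense set of $\xi$. It is enough to prove \eqref{eq:lsc} for these $\xi$. We apply \eqref{eq:slice} with the vector $3\varsigma\xi$ and $P=Y_h+(-2\varsigma,-\varsigma)\xi$, and obtain
$$
\varsigma^3\int_{Y_h}|a_h\cdot\xi|^2d\cH\le o(1)+C_\xi\,\varsigma^4 .
$$
As $\varsigma$ is arbitrary, the integral tends to zero. Since $a\cdot\xi\ne0$ a.e.\ on $\Pi$, this gives $\cH(Y_h)\to0$.
\end{proof}

\begin{lemma}\label{lem:horizontal}
Suppose that $\int_{B_1}|e(u_h)|^2+\int_{B_1}|\nu'_\Gamma|^2d\sigma_h\to0$. Then $K_0=\{y\in B_1:y_n\in T\}$ for a locally finite set $T\subset(-1,1)$. Moreover, there is a constant $\ell_0>0$ such that the layer between consecutive elements $t_1<t_2$ of $T\cap[-\frac34,\frac34]$ is void whenever $t_2-t_1<\ell_0$.
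\end{lemma}

\begin{proof}
The sequence is relaxed. We first show that two points $p,\tilde p\notin K_0$ with $p_n=\tilde p_n$ lie in equivalent components $U,V$. Choose $\rho$ with $B_{2\rho}(p)\subset\subset U$ and $B_{2\rho}(\tilde p)\subset\subset V$. If $|\xi-(\tilde p-p)|<\delta$, then $\int_{B_1}|\nu_\Gamma\cdot\xi|\,d\sigma_h\le C\delta+o(1)$. This integral bounds the integral over $y\in B_\rho(p)$ of the crossing number of $[y,y+\xi]$. Thus, for $\delta$ small and $h$ large, the crossing number vanishes for at least half of the points of $B_\rho(p)$. So $U$ and $V$ are both void or both solid. In the latter case, \eqref{eq:slice} shows that the affine functions $(a_h^U-a_h^V)\cdot\xi$ tend to zero. This holds for an open set of $\xi$, whence $\|a_h^U-a_h^V\|\to0$.

Let $T$ be the set of $t$ with $B_1\cap\{y_n=t\}\subset K_0$. It is locally finite because $\cH(K_0)<\infty$. Each height $t\notin T$ determines an equivalence class, which is locally constant in $t$. By Lemma \ref{lem:compare}, $K_0$ has no points at such heights.

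Suppose that the layer between $t_1$ and $t_2$ is solid, and that $q_0$ of the two adjacent layers are solid. Let $D:=B'_{1/2}\times(t_1-s,t_2+s)$ with $s$ small. We compute $\mu_0(D)$ by Lemma \ref{lem:flat}, and bound it by Lemma \ref{lem:compare} with $W$ the lateral boundary of $D$. This gives
$$
(q_0+2)\varphi_0(e_n)|B'_{1/2}|=\mu_0(D)\le q_0\varphi_0(e_n)|B'_{1/2}|+C(t_2-t_1+2s).
$$
Hence $t_2-t_1$ is bounded below.
\end{proof}

We fix $\delta_0:=\min\{\ell_0/5,1/100\}$ and $L:=c_1/(8c_2)$.

\begin{lemma}\label{lem:persist}
For every $\delta\in(0,\delta_0]$ there is $\eps>0$ with the following property. Suppose that $B_r(x)$ is $(\delta_0,\nu)$-layered, $E(x,r,\nu)+\omega(r)\le\eps$ and $|\tilde\nu-\nu|\le\eps$. Then $B_s(x)$ is $(\delta,\tilde\nu)$-layered for all $s\in[\delta r,r/2]$, and every point of $B_{r/2}(x)\cap(x+\nu^\perp)$ lies within $\delta r$ of $K$.
\end{lemma}

\begin{proof}
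Otherwise we find a blow-up sequence of counterexamples with $\nu=e_n$ and $t^\pm_h\to t^\pm$, to which Lemma \ref{lem:horizontal} applies. Here $0\in T\subset[t^--\delta_0,t^++\delta_0]$. Let $t_1<t_2$ be consecutive elements of $T\cap[-\frac34,\frac34]$. Either $t_2-t_1\le4\delta_0<\ell_0$, or $(t_1,t_2)$ meets $(t^-+\delta_0,t^+-\delta_0)$. In both cases the layer between them is void. By Lemma \ref{lem:flat}, no plane of $K_0$ has void on both sides. So $K_0\cap B_{3/4}$ is either one plane with at least one solid side, or two planes with void between them and solid outside. One of the planes contains the origin. The Kuratowski convergence now gives both conclusions for large $h$, a contradiction.
\end{proof}

We write $\sigma=\cH\res\Gamma^-+\cH\res\Gamma^+$. Here $\Gamma^-$ consists of the crack and of the points of $\p^*A$ with $\nu_A\cdot e_n\ge0$, while $\Gamma^+$ consists of the crack and of the remaining points of $\p^*A$.

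\begin{lemma}\label{lem:cone}
There is $\eps_1>0$ with the following property. Suppose that $B_r(x)$ is $(\delta_0,e_n)$-layered, $\omega(r)\le\eps_1$, and $E(x,s,e_n)\le\eps_1$ for all $s\le r$. Then:
\begin{itemize}
\item[(1)] for $s\le r$, every point of $B_{s/2}(x)\cap\{y_n=x_n\}$ lies within $s/100$ of $K$;
\item[(2)] if $x\in\Gamma^\pm$, the cone $\{y\in B_{r/2}(x):\pm(y_n-x_n)>L|y'-x'|\}$ is solid.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta:=\min\{\delta_0,L/100\}$. By Lemma \ref{lem:persist} and induction, $B_s(x)$ is $(\delta,e_n)$-layered for all $s\le r/2$, with parameters $t^\pm(s)$, and (1) holds.

Let $x\in\Gamma^-$, and suppose that $t^-(s)<-10\delta$ for some $s$. Then $t^+(s)=0$, so in $B_s(x)$ the heights in $(-9\delta,-\delta)$ are void and those above $\delta$ are solid. This forces $t^-(s/2)\le-17\delta$. Hence the same picture holds at all scales $2^{-k}s$. But $A$ blows up at $x$ to $\R^n$ or to a half-space whose outer normal satisfies $\nu_A\cdot e_n\ge0$, and neither is compatible with it. So $t^-(s)\ge-10\delta$ for all $s\le r/2$. A point $y$ of the lower cone satisfies $y_n-x_n<-\frac L2|y-x|$. Taking $s$ slightly larger than $|y-x|$, we see that $y$ is solid. The case $x\in\Gamma^+$ is symmetric.
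\end{proof}

\begin{lemma}[\textbf{Lipschitz approximation}]\label{lem:lip}
There is $\eps_2>0$ with the following property. After rescaling, let $0\in K$, let $B_1$ be $(\eps_2,e_n)$-layered with $t^-=0$, and let $E:=E(0,1,e_n)$ and the gauge be at most $\eps_2$. Set $(q,R):=(2,\frac18)$ if $t^+\le\frac1{64}$, and $(q,R):=(1,\frac1{128})$ otherwise. Define
\begin{gather*}
G:=\{x\in K\cap Z_R:\ E(x,s,e_n)\le\eps_1\text{ for all }s\le2/3\},\\
f^-(y'):=\min_{x\in K\cap\overline Z_R}\big(x_n+L|y'-x'|\big),\qquad f^+(y'):=\max_{x\in K\cap\overline Z_R}\big(x_n-L|y'-x'|\big),
\end{gather*}
and $U^\pm:=\{y\in Z_R:\pm(y_n-f^\pm(y'))>0\}$. Then $\sigma(Z_R\setminus G)\le CE$. The set $G\cap\Gamma^-$ lies in the graph of $f^-$, the set $U^-$ is solid, and $u|_{U^-}$ has an extension $v^-\in H^1(Z_R)$ with $\|v^--b^-\|^2_{H^1}\le CE$ for some rigid $b^-$. If $q=2$, the same holds with $+$ in place of $-$. If $q=1$, then $G\cap\Gamma^+=\emptyset$.
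\end{lemma}

\begin{proof}
Each $x\in K\cap Z_R\setminus G$ is the centre of a ball $B_s(x)$ with
$$
\int_{B_s(x)}|e(u)|^2+\int_{B_s(x)}|\nu'_\Gamma|^2d\sigma>\frac{\eps_1}2s^{n-1},
$$
and $s$ is small with $\eps_2$. Vitali's lemma and Proposition \ref{prop:density} give $\sigma(Z_R\setminus G)\le CE$.

The set $K\cap\overline Z_R$ lies in $B_{1/4}$ and has diameter less than $1/3$. Lemma \ref{lem:cone} applies at each $x\in G$ with $r=2/3$, and shows that $f^\pm(x')=x_n$ if $x\in G\cap\Gamma^\pm$. If $q=1$, the point $x+e_n/128$ is void, so $x\notin\Gamma^+$.

The sets $U^\pm$ (only $U^-$ if $q=1$) are connected, miss $K$ and contain solid points, so they are solid. They are uniformly Lipschitz and starshaped with respect to $B_{R/8}(\pm\frac34Re_n)$. Thus Korn's inequality \cite[Chapter I]{OSY} and the extension theorem hold in them with uniform constants.
\end{proof}

\section{Decay estimates}\label{sec:decay}

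Define
$$
d(x,r):=r^{-n}|B_{r/100}(x)\setminus A|,\qquad\Phi(x,r,\nu):=\frac{E(x,r,\nu)^2}{E(x,r,\nu)+d(x,r)^2}.
$$
Since $d\le1$, we have $\Phi\le E$, and $E\le2\sqrt\Phi$ if $\Phi\le1$. In the Griffith case $\Phi=E$.

\begin{proposition}\label{prop:decay}
There are $\tau\in(0,10^{-4})$ and $\eps_3>0$ such that, if $\omega(r)\le r^\gamma$ and $(x,r,\nu)$ is $\eps_3$-good, then there is a unit vector $\tilde\nu$ with
$$
|\tilde\nu-\nu|\le E(x,r,\nu)^{1/4}\qquad\text{and}\qquad\Phi(x,\tau r,\tilde\nu)\le\tfrac12\Phi(x,r,\nu).
$$
\end{proposition}

\begin{proof}
Fix $\tau\in(0,10^{-4})$ and a blow-up sequence for which $(0,1,e_n)$ is $\eps_h$-good, with $\eps_h\to0$. We write $E_h,j_h,d_h,\Phi_h$ for the quantities at $(0,1,e_n)$. We shall find $\tilde\nu_h$ with $|\tilde\nu_h-e_n|\le C\sqrt{E_h}$ and
\begin{equation}\label{eq:goal}
\Phi(0,\tau,\tilde\nu_h)\le C\tau^{\gamma/2}\Phi_h
\end{equation}
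along a subsequence, where $C$ depends neither on $\tau$ nor on the sequence. The proposition then follows by contradiction. Since $E_h\ge r_h^{\gamma/2}$, the gauge and the oscillation of $\varphi_h$ in $y$ are $O(E_h^2)$.

We may assume that $t_h^-=0$ and $t_h^+\to t\in[0,\infty]$, and that Lemma \ref{lem:lip} applies with $(q,R)$ independent of $h$. We set $t^-:=0$ and $t^+:=t$. When $q=1$, all objects with superscript $+$ are to be omitted. By Lemma \ref{lem:horizontal}, $K_0\cap\overline Z_R$ consists of the sections at the heights $t^\pm$. So $|f_h^\pm-t^\pm|\le\varsigma_h$ on $B'_R$, and $K_h\cap Z_R$ lies within $\varsigma_h$ of these sections, for some $\varsigma_h\to0$.

The functions $f_h^\pm$ need not be ordered over the holes of $K_h$. We therefore set $g_h^-:=f_h^-$ and $g_h^+:=\max\{f_h^-,f_h^+\}$. In the Griffith case, where $\Gamma^+=\Gamma^-$ and $t=0$, we set $g_h^+:=f_h^-$ instead. Then $G_h\cap\Gamma_h^\pm$ still lies in the graph of $g_h^\pm$. Let $\lambda_h$ be the sum of the area measures of these graphs over $B'_R$. We have
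\begin{equation}\label{eq:below}
\sigma_h\res G_h\le\lambda_h,\qquad\sigma_h(Z_R\setminus G_h)\le CE_h .
\end{equation}
In the integrals below, $\nu$ is the normal to $\Gamma_h$ or to the graphs; the two agree up to sign a.e.\ on the intersection. Finally, $z_h:=D_\xi\varphi_h(0,e_n)$.

\smallskip
{\it Step 1: oblique slicing.} We claim that there are $\xi_h$ with $\xi_h-z_h\to0$ such that, for every $\zeta\in C_c(B'_R)$ with $\zeta\ge0$,
\begin{equation}\label{eq:oblique}
\int_{Z_R}\zeta(\pi_h(y))\,|\nu\cdot\xi_h|\,d(\sigma_h-\lambda_h)\ge-o(E_h).
\end{equation}
Here $\pi_h(y)\in\R^{n-1}$ is the projection of $y$ along $\xi_h$ onto the nearest of the planes $\{y_n=t^\pm\}$. By the choice of $L$, each line in the direction $\xi_h$ through $\supp\zeta\times\{t^\pm\}$ meets the graph of $g_h^\pm$ exactly once. By \eqref{eq:area}, the integral with respect to $\lambda_h$ equals $q(\xi_h)_n\int\zeta$.

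If $t>0$, we take $\xi_h:=z_h$. A short segment across either plane has one solid and one void endpoint, so \eqref{eq:oblique} follows from \eqref{eq:area} without error.

Let $t=0$, so that $q=2$, and let $a_h=a_h^+-a_h^-$ be as in the definition of $j_h$. Put
$$
\xi_h:=z_h\pm\sqrt{j_h}\,\frac{a_h(0)}{|a_h(0)|},
$$
with the sign chosen so that $|a_h(0)\cdot\xi_h|\ge\sqrt{j_h}\,|a_h(0)|$. Since $1+|\nabla a_h|=j_h|a_h(0)|$ and $j_h\to0$,
\begin{equation}\label{eq:large}
\inf_{B_1}|a_h\cdot\xi_h|\ge\big(\sqrt{j_h}-Cj_h\big)|a_h(0)|\ge\frac{\sqrt{j_h}-Cj_h}{j_h}\to+\infty .
\end{equation}
Let $\varsigma:=1/(8c_2)$. By Korn's inequality, $\int|u_h-a_h^\pm|^2\le CE_h$ on the caps $B_1\cap\{\pm y_n>c_1\varsigma/2\}$. Let $Y'_h$ be the set of $p\in B'_R\times\{0\}$ for which $p+[-\varsigma,\varsigma]\xi_h$ has crossing number less than $2$. We apply \eqref{eq:slice} with the vector $3\varsigma\xi_h$ and $P=Y_h'+(-2\varsigma,-\varsigma)\xi_h$, and get $\int_{Y'_h}|a_h\cdot\xi_h|^2d\cH\le CE_h$. By \eqref{eq:large}, $\cH(Y'_h)=o(E_h)$, and \eqref{eq:oblique} follows from \eqref{eq:area}.

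\smallskip
{\it Step 2: lower bound.} On the graphs we have $|\nu\cdot\xi_h|\ge c$. Take $\zeta=1$ near $\overline{B'}_{3R/4}$ in \eqref{eq:oblique} and use \eqref{eq:below}. This gives
\begin{equation}\label{eq:tv}
(\lambda_h-\sigma_h\res G_h)(Z_{3R/4})+|\sigma_h-\lambda_h|(Z_{3R/4})\le CE_h .
\end{equation}
Now let $\zeta\in C_c(B'_{3R/4})$. The difference $\zeta(\pi_h(y))|\nu\cdot\xi_h|-\zeta(y')|\nu\cdot z_h|$ tends to zero uniformly on $K_h\cap Z_R$ and on the graphs. By \eqref{eq:tv}, we may therefore replace $\pi_h(y)$ by $y'$ and $\xi_h$ by $z_h$ in \eqref{eq:oblique}. We may further replace $\zeta$ by $\chi_{B'_\rho}$, for every $\rho\in(R/4,R/2)$ such that the weak* limit of $|\sigma_h-\lambda_h|/E_h$ does not charge $\p Z_\rho$. For such $\rho$,
$$
\int_{Z_\rho}|\nu\cdot z_h|\,d\sigma_h\ge I_h-o(E_h),\qquad I_h:=\sum_\pm\int_{B'_\rho}z_h\cdot(-\nabla g_h^\pm,1)\,dy'.
$$
Note that $I_h$ depends only on the values of $g_h^\pm$ on $\p B'_\rho$. In terms of the nonnegative measure
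$$
\mathfrak e_h:=\C_he(u_h):e(u_h)\,\mathcal L^n+\big(\varphi_h(0,\nu)-|\nu\cdot z_h|\big)\sigma_h
$$
we have shown that
\begin{equation}\label{eq:lower}
\mu_h(Z_\rho)\ge I_h+\mathfrak e_h(Z_\rho)-o(E_h).
\end{equation}

\smallskip
{\it Step 3: replacement by graphs.} Given $H^1$ functions $g^-\le g^+$ and $v^\pm$, let $[g^\pm,v^\pm]$ be the configuration with solid part $\{y_n<g^-\}\cup\{y_n>g^+\}$ and with displacements $v^-$ and $v^+$ on these two sets. Its surface measure is at most the sum of the area measures of the graphs.

Let $Y_h$ be the set of $y'\in B'_{3R/4}$ such that $(y',g_h^\pm(y'))\notin G_h\cap\Gamma_h^\pm$ for one of the signs, or such that $y'$ is the vertical projection of a point of $\Gamma_h\cap Z_R\setminus G_h$. By \eqref{eq:below} and \eqref{eq:tv}, $|Y_h|\le CE_h$.

Over a.e.\ $y'\notin Y_h$ we have $g_h^\pm=f_h^\pm$, and the vertical line meets $\Gamma_h\cap Z_R$ exactly on the graphs. If $g_h^-(y')<g_h^+(y')$, these two points are not on the crack, so they are in $\p^*A_h$ and the segment between them lies outside $A_h$. If $q=1$, the same holds for the segment above the graph. Thus $(A_h,u_h)$ agrees with $[g_h^\pm,v_h^\pm]$ on this line. Over $Y_h$ the two configurations can differ only at heights within $\varsigma_h$ of $t^\pm$. Hence
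\begin{equation}\label{eq:agree}
(A_h,u_h)=[g_h^\pm,v_h^\pm]\quad\text{in }Z_{3R/4},\text{ outside a set of measure }o(E_h).
\end{equation}

The bound on $|Y_h|$ also gives $\int_{B'_{3R/4}}|\nabla g_h^\pm|^2\le CE_h$. Let $m_h^\pm$ be the mean of $g_h^\pm$ on $B'_{3R/4}$. Then
$$
\hat g_h^\pm:=\frac{g_h^\pm-m_h^\pm}{\sqrt{E_h}}\wk\hat g^\pm\ \text{ in }H^1(B'_{3R/4}),\qquad
\hat v_h^\pm:=\frac{v_h^\pm-b_h^\pm}{\sqrt{E_h}}\wk\hat v^\pm\ \text{ in }H^1(Z_R),
$$
and the limits have norms at most $C$. Fix $\rho\in(R/4,R/2)$ such that \eqref{eq:lower} holds, \eqref{eq:wall} holds for the set in \eqref{eq:agree}, and Lemma \ref{lem:glue} applies to these sequences in $B'_\rho$ and $Z_\rho$.

Set $F_h(p):=\varphi_h(0,(-p,1))-z_h\cdot(-p,1)$. Then $0\le F_h(p)\le C|p|^2$, and as $s\to0$ and $h\to\infty$,
$$
s^{-2}F_h(sp)\to Q(p):=\tfrac12D^2\varphi_0(e_n)(p,0)\cdot(p,0)
$$
locally uniformly. With $H^\pm:=\{\pm(y_n-t^\pm)>0\}$, define
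$$
\cJ(\psi,w):=\sum_\pm\Big(\int_{B'_\rho}Q(\nabla\psi^\pm)\,dy'+\int_{Z_\rho\cap H^\pm}\C_0e(w^\pm):e(w^\pm)\,dy\Big).
$$
Let $\psi^\pm\in\hat g^\pm+C_c^\infty(B'_\rho)$ and $w^\pm\in\hat v^\pm+C_c^\infty(Z_\rho)$, with $\psi^+=\psi^-$ in the Griffith case. Let $\psi_h^\pm$ and $w_h^\pm$ be given by Lemma \ref{lem:glue}. Truncate $m_h^\pm+\sqrt{E_h}\,\psi_h^\pm$ at the levels $t^\pm-R/16$ and $t^\pm+R/16$, and call $\tilde g_h^-$ and $\tilde g_h^+$ the minimum and the maximum of the two resulting functions. These operations do not change the values near $\p B'_\rho$ and do not increase $\sum_\pm\int F_h(\nabla\,\cdot\,)$. We apply Lemma \ref{lem:paste} in $Z_\rho$ to $[\tilde g_h^\pm,b_h^\pm+\sqrt{E_h}\,w_h^\pm]$. Since $\varphi_h$ is even and $\psi_h^\pm$, $w_h^\pm$ converge strongly in $H^1$, we obtain
\begin{equation}\label{eq:upper}
\mu_h(Z_\rho)\le I_h+E_h\,\cJ(\psi,w)+o(E_h).
\end{equation}

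\smallskip
{\it Step 4: the limit problem.} Let $X_h$ be the set of $y'\in B'_\rho\setminus Y_h$ at which $|\nabla g_h^\pm|\le E_h^{1/4}$ for both signs, and let $H_h^\pm:=Z_\rho\cap\{\pm(y_n-t^\pm)>\varsigma_h\}$. Then $|B'_\rho\setminus X_h|\to0$ and
\begin{equation}\label{eq:split}
\frac{\mathfrak e_h(Z_\rho)}{E_h}=\sum_\pm\Big(\int_{X_h}Q(\nabla\hat g_h^\pm)+\int_{H_h^\pm}\C_0e(\hat v_h^\pm):e(\hat v_h^\pm)\Big)+\mathfrak r_h+o(1),
\end{equation}
where $\mathfrak r_h\ge0$ accounts for the remaining parts of $Z_\rho$ and of $\Gamma_h$. By weak lower semicontinuity, \eqref{eq:lower} and \eqref{eq:upper},
$$
\cJ(\hat g,\hat v)\le\liminf_{h\to\infty}\frac{\mathfrak e_h(Z_\rho)}{E_h}\le\limsup_{h\to\infty}\frac{\mathfrak e_h(Z_\rho)}{E_h}\le\cJ(\psi,w).
$$
Hence $\hat g^\pm$ solve $\mathrm{div}\,DQ(\nabla\hat g)=0$ in $B'_\rho$, and $\hat v^\pm$ solve the system of $\C_0$ in $Z_\rho\cap H^\pm$ with zero traction on $\{y_n=t^\pm\}$. By the regularity theory for constant coefficients,
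\begin{equation}\label{eq:elliptic}
|\nabla\hat g^\pm|+|\nabla^2\hat g^\pm|\le C\ \text{ in }B'_\tau,\qquad|\nabla\hat v^\pm|\le C\ \text{ in }B_\tau\cap H^\pm .
\end{equation}
The choice $(\psi,w)=(\hat g,\hat v)$ shows that $\mathfrak r_h\to0$, and that $\chi_{X_h}\nabla\hat g_h^\pm$ and $\chi_{H_h^\pm}e(\hat v_h^\pm)$ converge strongly in $L^2$.

Let $\tilde\nu_h$ be the unit vector in the direction $(-\sqrt{E_h}\,\nabla\hat g^-(0),1)$. On the graphs, $|\nu\wedge\tilde\nu_h|^2\le CE_h|\nabla\hat g_h^\pm-\nabla\hat g^-(0)|^2$. The part of $\sigma_h\res Z_\rho$ that does not lie over $X_h$ has mass $o(1)$, and on it $|\nu\wedge\tilde\nu_h|^2\le2|\nu'|^2+CE_h$. By \eqref{eq:calib} and $\mathfrak r_h\to0$, it contributes $o(E_h)$ to the excess. Together with \eqref{eq:elliptic}, this gives for large $h$
\begin{equation}\label{eq:newE}
\tilde E_h:=E(0,\tau,\tilde\nu_h)\le C(\tau^{\gamma/2}+\Delta^2)E_h .
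\end{equation}
Here $\Delta:=|\nabla\hat g^+(0)-\nabla\hat g^-(0)|\le C$ if $t\le\tau$. If $t>\tau$, the upper graph does not meet $B_\tau$ and $\Delta:=0$.

\smallskip
{\it Step 5: proof of \eqref{eq:goal}.} Write $\tilde d_h:=d(0,\tau)$ and $\tilde\Phi_h:=\Phi(0,\tau,\tilde\nu_h)$. We use that $\tilde\Phi_h\le\min\{\tilde E_h,\tilde E_h^2/\tilde d_h^2\}$.

If $t>\tau$, which includes the case $q=1$, then $\tilde d_h\ge c$ for large $h$. So $\tilde\Phi_h\le C\tau^\gamma E_h^2\le C\tau^\gamma\Phi_h$.

If $0<t\le\tau$, then $d_h\le Ct$ and $\tilde d_h\ge ct/\tau$ for large $h$. So $\tilde\Phi_h\le C\tau^2E_h^2/t^2\le C\tau^2\Phi_h$.

Let $t=0$. By \eqref{eq:agree},
$$
d_h\le\int_{B'_{1/100}}(g_h^+-g_h^-)+o(E_h),\qquad\tilde d_h\ge\tau^{-n}\int_{B'_{\tau/200}}(g_h^+-g_h^-)-o(E_h).
$$
Let $m_h:=m_h^+-m_h^-\ge0$. If $m_h/\sqrt{E_h}\to\infty$, then $d_h\le Cm_h$ and $\tilde d_h\ge cm_h/\tau$, and we conclude as in the previous case. Otherwise $(g_h^+-g_h^-)/\sqrt{E_h}$ converges to a nonnegative solution $g$ of $\mathrm{div}\,DQ(\nabla g)=0$ in $B'_{1/32}$. Let $k:=g(0)$. By Harnack's inequality and the gradient estimate, $ck\le g\le Ck$ in $B'_{1/100}$ and $\Delta\le C\min\{1,k\}$. In particular, $\Phi_h\ge cE_h/(1+k^2)$ for large $h$. If $k^2\le\tau^{\gamma/2}$, then
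$$
\tilde\Phi_h\le\tilde E_h\le C\tau^{\gamma/2}E_h\le C\tau^{\gamma/2}\Phi_h .
$$
If $k^2>\tau^{\gamma/2}$, then $\tilde E_h\le C\min\{1,k^2\}E_h$ and $\tilde d_h\ge ck\sqrt{E_h}/\tau$, whence
$$
\tilde\Phi_h\le C\tau^2\,\frac{\min\{1,k^4\}}{k^2}\,E_h\le C\tau^2\,\frac{E_h}{1+k^2}\le C\tau^2\Phi_h .
$$
This proves \eqref{eq:goal}.
\end{proof}

From now on $\tau$ is fixed. The condition on the jump passes to smaller balls.

\begin{lemma}\label{lem:jump}
There is $\eps_4>0$ with the following property. Suppose that $B_r(x)$ is $(\tau/100,\nu)$-layered, $E(x,r,\nu)\le\eps_4$ and $j(x,r,\nu)\le\eps\le1$. Then $j(\tilde x,\tau r,\tilde\nu)\le\eps$ for all $\tilde x\in K\cap B_{r/2}(x)$ and $|\tilde\nu-\nu|\le1/100$.
\end{lemma}

\begin{proof}
Rescale so that $(x,r,\nu)=(0,1,e_n)$. We may assume that both balls $B_{\tau/8}(\tilde x\pm\tau\tilde\nu/2)$ are solid. Then the caps $D^\pm:=\{y\in B_1:\pm(y_n-\tilde x_n)>\tau/2\}$ are solid, for otherwise the height $\tilde x_n\pm2\tau/5$ would be void. As $0\in K$, we have $|\tilde x_n|\le\tau/2$. So $D^\pm$ contains $B_{1/8}(\pm e_n/2)$ and a fixed fraction of the corresponding small ball. Let $a$ and $\tilde a$ be the rigid displacements that define the two values of $j$. Korn's inequality in the caps and in the small balls gives $\|\tilde a-a\|+|\nabla\tilde a-\nabla a|\le C\sqrt{\eps_4}\le1/8$. Since $1+|\nabla a|\le\eps|a(0)|$,
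$$
\sqrt\tau+\tau|\nabla\tilde a|\le\tfrac14\eps|a(0)|,\qquad|\tilde a(\tilde x)|\ge|a(0)|-\tfrac12(1+|\nabla a|)\ge\tfrac12|a(0)| .\qedhere
$$
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{th:eps}]
Rescale so that $(x_0,r,\nu)=(0,1,e_n)$ and $t^-=0$. We may assume that $\eps_3\le\min\{\delta_0,\tau/100\}$. Let $x\in K\cap B_{1/2}$. By Lemma \ref{lem:jump}, the triple $(x,\tau,e_n)$ is $C\eps_0$-good. If $\eps_0$ is small, we obtain by induction unit vectors $\nu_1=e_n,\nu_2,\dots$ such that $(x,\tau^k,\nu_k)$ is $\eps_3$-good and
$$
\Phi(x,\tau^k,\nu_k)\le C2^{-k}\eps_0,\qquad E(x,\tau^k,\nu_k)\le C(2^{-k}\eps_0)^{1/2},\qquad|\nu_{k+1}-\nu_k|\le C(2^{-k}\eps_0)^{1/8}.
$$
Indeed, Proposition \ref{prop:decay} provides $\nu_{k+1}$ and the decay of $\Phi$, Lemma \ref{lem:persist} the layered structure, and Lemma \ref{lem:jump} the bound on $j$. Let $\nu(x):=\lim\nu_k$ and define $\alpha$ by $\tau^{2\alpha}=2^{-1/4}$. Then
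\begin{equation}\label{eq:iter}
|\nu(x)-e_n|\le C\eps_0^{1/8},\qquad E(x,s,\nu(x))\le C\eps_0^{1/4}s^{2\alpha}\quad\text{for }s\le1/2 ,
\end{equation}
which gives \eqref{eq:morrey}. If $x,y\in K\cap B_{1/2}$ and $s:=|x-y|\le1/4$, we compare \eqref{eq:iter} on $B_s(x)\subset B_{2s}(y)$ and use $\sigma(B_s(x))\ge c_*s^{n-1}$. We get $|\nu(x)-\nu(y)|\le C|x-y|^\alpha$. By Lebesgue's theorem, $\nu_\Gamma=\pm\nu(x)$ at $\sigma$-a.e.\ $x$.

We now apply Lemma \ref{lem:lip}. By \eqref{eq:iter}, $G=K\cap Z_R$. So $K\cap Z_R$ lies in the union of the graphs of $f^\pm$, and in the graph of $f^-$ if $q=1$.

We claim that the vertical projection of $K\cap Z_R$ contains $B'_{R/4}$. If it missed a point $y'\in B'_{R/4}$, the largest open disc centred at $y'$ that it misses would have on its boundary the projection of some $x\in K\cap Z_R$. This contradicts Lemma \ref{lem:cone}(1) at $x$ for small $s$.

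If $q=1$, it follows that $K$ is the graph of $f^-$ over $B'_{R/4}$, with solid below and void above. If $q=2$, it follows that $f^-\le f^+$ on $B'_{R/4}$. Let $O'$ be a component of $\{f^-<f^+\}$. The region between the graphs over $O'$ is connected and misses $K$. If it were solid, there would be no point of $\p^*A$ over $O'$. There would be no point of the crack either, as such points lie on both graphs. So $K$ would have no point over $O'$, contrary to the claim. Thus the region is void, and both graphs are contained in $K$.

In either case, $\nabla f^\pm(x')=-\nu(x)'/\nu(x)_n$ at a.e.\ point $x$ of the graphs. Hence $f^\pm\in C^{1,\alpha}$, and $Z_{R/4}$ is regular.
\end{proof}

\begin{proposition}\label{prop:porous}
For every $\eps>0$ there is $\kappa>0$ with the following property. If $x\in K$, $B_r(x)\subset\Omega$ and $r+\omega(r)\le\kappa$, then there is an $\eps$-good triple $(y,s,\nu)$ with $B_s(y)\subset B_r(x)$ and $s\ge\kappa r$.
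\end{proposition}

\begin{proof}
Call a blow-up sequence \emph{bad} if $0\in K_0$ and if, for each $s>0$ and all large $h$, $B_1$ contains no $\eps$-good ball of radius at least $s$. If the proposition fails, a bad sequence exists. Let $y\in K_0$ and $s_k\to0$. If $h_k\to\infty$ fast enough, the rescalings of $(A_{h_k},u_{h_k})$ in $B_{s_k}(y)$ form again a bad sequence, whose limit measures are blow-ups of $\mu_0$ and $\sigma_0$ at $y$. We use this twice.

First, $\cH(K_0)>0$, and $\mu_0(B_s(y)\setminus K_0)=o(s^{n-1})$ for $\cH$-a.e.\ $y\in K_0$. Blowing up at such a point, we may assume that $\mu_0\le C\sigma_0$, so that the sequence is relaxed. By Lemma \ref{lem:compare}, $B_1\setminus K_0$ is disconnected. Let $U$ be one of its components. Since $B_1\cap\p U\subset K_0$, the set $U$ has finite perimeter in $B_1$ \cite[Proposition 3.62]{AFP}. This perimeter is positive by the relative isoperimetric inequality. At $\cH$-a.e.\ $y\in B_1\cap\p^*U$ the set $K_0\setminus\p^*U$ has density zero. Blowing up at such a point and rotating, we obtain a bad relaxed sequence with $K_0=B_1\cap\Pi$, where $\Pi=\{y_n=0\}$.

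Let $y\in\Pi\cap B_{1/2}$, $K_h\ni y_h\to y$, and $s<1/4$. By Lemma \ref{lem:flat}, $E(y_h,s,e_n)\to0$ and $B_s(y_h)$ is $(\eps,e_n)$-layered for large $h$. If $q=1$, then $j(y_h,s,e_n)=0$ for large $h$. If $q=2$, let $a_h$ and $a$ be as in the proof of Lemma \ref{lem:flat}, and choose $y$ with $a(y)\ne0$. Since $\liminf\|a_h\|>0$,
$$
\limsup_{h\to\infty}j(y_h,s,e_n)\le C'\sqrt s/|a(y)| ,
$$
with $C'$ independent of $s$. For small $s$ this is less than $\eps$. In both cases the sequence is not bad, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:partial}]
In Steps 1 and 2 we replace $\gamma$ by $\gamma/2$, so that $\omega(r)\le r^\gamma$ for small $r$. We fix $\Omega'\subset\subset\Omega$ and consider only small radii. Constants other than $\kappa$, $c'$ and the exponents may depend on $\Omega'$ and on $(A,u)$.

\smallskip
{\it Step 1: proof of {\rm(1)}.} Let $T_\rho$ be the set of $x\in K\cap\Omega'$ that are singular or satisfy
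$$
\int_{B_s(x)}|e(u)|^2>(s/\rho)^{2\alpha}s^{n-1}\qquad\text{for some }s\le\rho .
$$
These sets increase with $\rho$. By Proposition \ref{prop:porous} and Theorem \ref{th:eps}, there is a constant $\kappa\in(0,1)$ such that every ball $B_r(x)$ centred on $K\cap\Omega'$ contains a ball $B_{\kappa r}(y)$ that is centred on $K$ and misses $T_{\kappa r}$.

Fix $\rho$ and let $m(r):=\sigma(\{\dist(\cdot,T_\rho)<r\})$. For $r\ge\rho/\kappa$, take a maximal $2r$-separated subset $\{x_1,\dots,x_N\}$ of $T_\rho$. By Proposition \ref{prop:density}, $m(r)\le C_*N(3r)^{n-1}$. The balls $B_r(x_i)$ are disjoint. Each contains a ball $B_{\kappa r/2}(y_i)$, centred on $K$, on which $\kappa r/2\le\dist(\cdot,T_\rho)<r$. Hence $m(r)-m(\kappa r/2)\ge c'm(r)$, with $c'>0$ depending only on the data. By iteration,
\begin{equation}\label{eq:tube}
\sigma(\{\dist(\cdot,T_\rho)<\rho\})\le C\rho^{\eta_1}
\end{equation}
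for some $\eta_1>0$. By the lower density estimate, the singular set in $\Omega'$ is covered by $C\rho^{\eta_1+1-n}$ balls of radius $\rho$. This proves (1).

\smallskip
{\it Step 2: proof of {\rm(3)}.} Take a maximal $s$-separated subset $\{x_i\}$ of $K\cap\Omega'$ and let $\rho:=\sqrt s$. There are at most $Cs^{1-n}$ points $x_i$, and by \eqref{eq:tube} at most $Cs^{1-n+\eta_1/2}$ of them lie in $T_\rho$. The integral of $|e(u)|^2$ over $B_{2s}(x_i)$ is at most $Cs^{n-1}$ for these, and at most $Cs^{n-1+\alpha}$ for the others. Thus
$$
\int_{\{\dist(\cdot,K\cap\Omega')<s\}}|e(u)|^2\le Cs^{\eta_2},\qquad\eta_2:=\min\{\alpha,\eta_1/2\}.
$$
Let $p>1$, and let $B_{2r}(y)$ be a ball that misses $K$. The interior $L^p$ estimates for systems with continuous coefficients, Korn's inequality and the upper density estimate give
$$
\int_{B_r(y)}|e(u)|^{2p}\le Cr^n\Big(r^{-n}\int_{B_{2r}(y)}|e(u)|^2\Big)^p\le Cr^{1-p}\int_{B_{2r}(y)}|e(u)|^2 .
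$$
Hence, on a compact subset of $\Omega'$, the integral of $|e(u)|^{2p}$ over $\{s<\dist(\cdot,K)\le2s\}$ is at most $Cs^{1-p+\eta_2}$. Summing over dyadic $s$, we obtain (3) with any exponent $2p<2+2\eta_2$.

\smallskip
{\it Step 3: proof of {\rm(2)}.} We return to the original $\gamma$ and work in a regular cylinder. By symmetry it suffices to consider $f:=f^-$. Let $U$ be its subgraph and let $y$ be a point of its graph. Since $\cH(K\setminus\Gamma)=0$, $\sigma$ is the sum of the area measures of the graphs. So a change of $u$ in $U$ does not increase the surface energy.

Let $w$ minimize the elastic energy in $U\cap B_r(y)$ with $w=u$ on $U\cap\p B_r(y)$. Almost minimality gives $\int|e(u-w)|^2\le Cr^{n-1+\gamma}$. Since $f$ is $C^1$ and $\C$ is continuous, flattening the boundary and freezing the coefficients gives
$$
\int_{U\cap B_{\vartheta r}(y)}|e(w)|^2\le C\vartheta^n\int_{U\cap B_r(y)}|e(w)|^2
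$$
for each fixed $\vartheta\in(0,1)$ and all small $r$. The usual iteration yields $\int_{U\cap B_r(y)}|e(u)|^2\le Cr^{n-1+\gamma}$. By Korn's inequality, $u|_U$ has an $H^1$ extension to $B_r(y)$ with the same bound.

Let $F(p):=\varphi(y,(-p,1))$, let $\bar p$ be the mean of $\nabla f$ on $B':=B'_r(y')$, and let $g$ solve $\mathrm{div}(D^2F(\bar p)\nabla g)=0$ in $B'$ with $g=f$ on $\p B'$. By Schauder's estimates, $|\nabla f-\bar p|+|\nabla g-\bar p|\le Cr^\alpha$. Replace $(f^-,f^+)$ by $(\min\{g,f^+\},\max\{g,f^+\})$, or simply replace the graph by that of $g$ in case (a) and in the Griffith case. Using the extension of $u$ on the lower side, we find
$$
\int_{B'}F(\nabla f)\le\int_{B'}F(\nabla g)+Cr^{n-1+\gamma}.
$$
Expanding $F$ at $\bar p$ gives
$$
\int_{B'}|\nabla f-\nabla g|^2\le o(1)\int_{B'}|\nabla f-\bar p|^2+Cr^{n-1+\gamma}\qquad\text{as }r\to0 .
$$
Campanato's iteration now yields $f\in C^{1,\gamma/2}_\loc$.
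\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sdri}]
The configuration $(A,u)$ minimizes $\mu$ among all configurations of the same volume that agree with it outside a compact subset of $\Omega$. In particular, $\mathrm{div}(\C e(u))=0$ in $A^\circ$. If $\mathtt v=|\Omega|$, it is a Griffith minimizer. Otherwise, by Proposition \ref{prop:volume}, it is an almost minimizer with a power gauge whose exponent depends only on the data. Since (H3) remains true when $\gamma$ is decreased, Theorem \ref{th:partial} applies. By Proposition \ref{prop:density}, $\cH(K\setminus\Gamma)=0$. Hence $|K|=0$, and the assertions on $A^\circ$ follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hinge}]
Let $\Omega:=(-2,2)^2$, $D:=[-1,1]^2$, $a(x):=(-x_2,x_1)$ and $w_k:=k\,a\,\chi_{\{x_2>0\}}$. Let $u_k$ minimize $\mu(\Omega)$ among the functions in $GSBD^2(\Omega)$ equal to $w_k$ outside $D$. A minimizer exists by the compactness and semicontinuity theorem \cite[Theorem 1.1]{CC}.

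The two rigid displacements agree at the origin, which makes it convenient to leave a small ligament there. Indeed, let $\zeta\in C_c^\infty(B_2)$ be equal to $1$ on $B_1$. Comparison with $(1-\zeta(\cdot/s))w_k$ gives
$$
\mu_k(D)\le4-4s+Ck^2s^2<4\qquad\text{for small }s .
$$
Let $Y_k$ be the set of $x_1\in(-1,1)$ whose vertical line misses $J_{u_k}$. By slicing,
$$
\int_D|e(u_k)|^2\ge\frac{k^2}2\int_{Y_k}x_1^2\,dx_1,\qquad\int_D|\nu_\Gamma\cdot e_2|\,d\sigma_k\ge4-2|Y_k| .
$$
Therefore
$$
\frac{k^2}2\int_{Y_k}x_1^2\,dx_1\le\int_D|e(u_k)|^2+\int_D(1-|\nu_\Gamma\cdot e_2|)\,d\sigma_k<2|Y_k| .
$$
It follows that $|Y_k|\to0$ and $|Y_k\cap[-2/k,2/k]|>0$.

By scale invariance we may regard $(u_k)$ as a blow-up sequence in $B_1$, and Lemma \ref{lem:horizontal} applies to it. The first part of its proof, used with $\tilde p$ outside $D$, shows that $u_k-w_k\to0$ in $H^1_\loc(B_1\setminus(K_0\cup\{x_2=0\}))$. So all components in the upper half-disc are equivalent, and so are those in the lower one, while the two classes are different. By Lemma \ref{lem:compare}, $K_0$ is the horizontal diameter.

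At points of $K_k$ that converge to $(\pm\frac12,0)$ we have $\limsup_kj(\cdot,s,e_2)\le Cs$. By Theorem \ref{th:eps}, for large $k$ the set $K_k$ is a $C^1$ graph over the $x_1$-axis in fixed neighbourhoods of $(\pm\frac12,0)$. Suppose that $K_k\cap B_{3/4}\cap\{|x_1|\le\frac12\}$ contains no singular point. Then it is a compact one-dimensional manifold with exactly two boundary points, and so it contains an arc joining them. As $\cH^1(K_k\setminus J_{u_k})=0$, this gives $|Y_k\cap[-\frac12,\frac12]|=0$, a contradiction. Hence this set contains a singular point $x_k$. For large $k$, the ball $B_{1/4}(x_k)$ has the required properties after rescaling.
\end{proof}

\appendix
\section{The volume constraint}\label{app}

A penalization of the volume constraint is given in \cite{KP24,KP26}. For completeness we prove directly the local statement that we need.

\begin{proposition}\label{prop:volume}
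Let $0<|A|<|\Omega|$, and let $(A,u)$ minimize $\mu$ under compactly supported changes that preserve the volume. Then $(A,u)$ is an almost minimizer with $\omega(r)\le\Lambda r^{\gamma'}$ for some $\Lambda$ and all small $r$, where $\gamma'>0$ depends only on the data.
\end{proposition}

\begin{proof}
Fix two distinct points of $\Omega\cap\p^*A$ at which the elastic energy and the crack have zero $(n-1)$-dimensional density. A small ball is far from at least one of them, which we call $x_0$. A competitor in a ball of radius $r$ changes the volume by at most $|B_r|$. It thus suffices to estimate the cost of changing the volume by a given small amount $V$ near $x_0$. We choose coordinates with $\nu_A(x_0)=e_n$, and fix $\psi_0\in C_c^\infty(B'_{1/512})$ with $\int\psi_0=1$.

\smallskip
{\it Step 1: the cost is $o(|V|^{(n-1)/n})$.} Rescale $B_r(x_0)$ and let $r\to0$. Then $A_r\to\{y_n<0\}$, $\sigma_r\wk^*\cH\res\{y_n=0\}$ and $\int_{B_1}|e(u_r)|^2\to0$. Let $\varsigma_r\to0$ so slowly that the cylinder $B'_{1/2}\times(-\frac12-\varsigma_r,-\varsigma_r)$ has $\sigma_r$-measure $o(1)$. By \eqref{eq:ccs} in this cylinder, Korn's inequality and extension, we find $v_r\in H^1(Z_{1/2})$ with $\int|e(v_r)|^2\to0$ that agrees with $u_r$ on $Z_{1/2}\cap\{y_n<0\}$ outside a set of measure $o(1)$.

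For small $|s|$, replace $(A_r,u_r)$ in $Z_\rho$ by the solid $\{y_n<s\psi_0(y')\}$ with displacement $v_r$. Here $\rho\in(\frac14,\frac12)$ is chosen by the coarea formula, so that the cost on $\p Z_\rho$ is $o(1)$. The energy increases by at most $C|s|+o(1)$. The volume changes by $s+o(1)$, with an error independent of $s$. Given a small $s_0>0$, we choose $r$ by $|V|=s_0r^n/2$. For small $V$ we then achieve the change $V$ at a cost at most $Cs_0r^{n-1}\le Cs_0^{1/n}|V|^{(n-1)/n}$.

Consequently $(A,u)$ is an almost minimizer for some gauge $\omega$, and Sections \ref{sec:density} and \ref{sec:compact} apply to it.

\smallskip
{\it Step 2: regularity at $x_0$.} By Proposition \ref{prop:density}, $K$ blows up at $x_0$ to its tangent plane. So for small $r$ the triple $(x_0,r,e_n)$ is $\eps$-good with $t^+=+\infty$, where $\eps$ is as small as we wish. The property $t^+\ge1/2$ passes from each ball of the iteration in the proof of Theorem \ref{th:eps} to the next. Hence Proposition \ref{prop:decay} is needed only with $q=1$. In these two proofs the bound $\omega(r)\le r^\gamma$ is used only for \eqref{eq:upper}; elsewhere it is enough that $\omega(r)$ be small.

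For $q=1$ we can obtain \eqref{eq:upper} from competitors that preserve the volume, for which Lemma \ref{lem:paste} holds without the gauge. We restrict to test functions with $\int(\psi^--\hat g^-)=0$. By \eqref{eq:agree}, the competitor then changes the volume by $o(\sqrt{E_h})$. We correct this by adding $c_h\sqrt{E_h}\,\psi_0$ to $\tilde g_h^-$, with $c_h\to0$, at a cost $o(E_h)$. In Step 4 we now find that $\mathrm{div}\,DQ(\nabla\hat g^-)$ is constant. The derivatives of $\hat g^-$ still solve the homogeneous equation, so \eqref{eq:elliptic} holds, and the rest of the proof for $q=1$ is unchanged. Thus the conclusions of Theorem \ref{th:eps} hold at $x_0$, with a regular cylinder of type (a).

\smallskip
{\it Step 3: a power gauge.} Take $x_0$ as the origin. By \eqref{eq:morrey} and Korn's inequality, the restriction of $u$ to $A^\circ\cap Z_r$ has an $H^1$ extension to $Z_r$ with elastic energy at most $C'r^{n-1+2\alpha}$. Let $\gamma_1:=\min\{\gamma,2\alpha\}$, and replace $f^-$ by $f^-\pm r^{1+\gamma_1}\psi_0(\cdot/r)$. This changes the volume by $V=\pm r^{n+\gamma_1}$, at a cost at most
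$$
C'r^{n-1+\gamma_1}=C'|V|^{\frac{n-1+\gamma_1}{n+\gamma_1}}.
$$
The proposition follows with $\gamma':=\gamma_1/(n+\gamma_1)$.
\end{proof}

\end{document}
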